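\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}

\def\PP{\mathbb{P}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\eo{e_{\mathrm{orb}}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Bk}{Bk}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title[Cuspidal curves of arbitrary genus]{Cuspidal curves of arbitrary genus,\\ minimal models and the number of cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Palka proved that a complex rational cuspidal plane curve has at most six cusps. We remove the rationality assumption. A cuspidal plane curve of genus $g$ has at most $\min(3g+5,\,2g+12)$ cusps, unless it is dual to a smooth cubic. For large $g$ it has at most $2g+8$ cusps, and there are curves with $2g+6$ cusps. The previous bound in positive genus was $(21g+17)/2$. The proofs use minimal models of pairs in which the curve has a small, variable coefficient.
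\end{abstract}

\maketitle

\section{Main results}

An irreducible complex curve $\bar E\subseteq\PP^2$ is \emph{cuspidal} if each of its singular points is a \emph{cusp}, that is, has one analytic branch. Such a curve is homeomorphic to its normalization. We ask how the number $c$ of cusps is restricted by the genus $g$ of the normalization. No assumption is made on the degree or on the types of the cusps.

Tono \cite{To} proved that $c\leq (21g+17)/2$; see also \cite{Or}. For $g=0$ Palka \cite[Theorem 1.4]{Pa} lowered the bound to six. His tool was the Minimal Model Program for $(X,\frac12D)$, where $(X,D)$ is a log resolution of $(\PP^2,\bar E)$. By the same method Koras and Palka \cite{KP} reached the optimal bound for $g=0$, which is four. In positive genus we know of no improvement of Tono's inequality. There are strong bounds in terms of the degree, see \cite{Hi} and \cite[\S 11]{La}, but the degree is not bounded in terms of $g$.

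We determine the maximal number of cusps in every genus up to a small additive constant.

\begin{theorem}\label{thm:1}
Let $\bar E\subseteq\PP^2$ be a cuspidal curve of genus $g$ with $c$ cusps. Then:
\begin{enumerate}[(1)]
\item $c\leq 3g+5$, unless $\bar E$ is dual to a smooth cubic, in which case $g=1$ and $c=9$.
\item $c\leq 2g+12$.
\item If $g$ is larger than some absolute constant then $c\leq 2g+8$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2}
For every sufficiently large $g$ there is a cuspidal plane curve of genus $g$ with $2g+6$ cusps.
\end{theorem}

For $g=1$ part (1) replaces Tono's bound $19$ by the optimal bound $9$ and identifies the extremal curves. For $g=0$ it gives a short proof that $c\leq5$, which is stronger than the bound in \cite{Pa} and weaker than the one in \cite{KP}. By Theorem \ref{thm:2} the coefficient $2$ is optimal. We do not determine the exact maximum for large $g$: it is $2g+6$, $2g+7$ or $2g+8$.

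Part (3) rests on a description of curves with many cusps. We call a pencil of plane curves \emph{structural} if its only base point $q$ is a cusp of $\bar E$ and a general member with $q$ removed is isomorphic to $\C^1$. Its \emph{degree on $\bar E$} is the degree of the induced map from the normalization of $\bar E$ to $\PP^1$.

\begin{theorem}\label{thm:3}
If $g$ is sufficiently large and $c\geq 2g+6$ then there is a structural pencil whose degree on $\bar E$ is $4$, $5$ or $6$.
\end{theorem}

The key result is Theorem \ref{thm:model}, a counterpart for arbitrary genus of the alternative ``fibered or numerically bounded'' in \cite[Theorem 1.1]{Pa}. The idea of running the Minimal Model Program with a fractional boundary is taken from there, but our boundary is different. We give $\bar E$ a variable coefficient $t\leq\frac12$, resolve only the cusps at which $(\PP^2,t\bar E)$ is not log canonical, and give the exceptional curves coefficient $1$. The remaining cusps are counted by Langer's orbifold Euler number. If nothing has to be resolved, this is the method of \cite[\S 11]{La}. The control of Euler numbers along the contractions follows the pattern known for reduced boundaries, see \cite{Mi}, \cite{KM}.

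\section{Preliminaries}

\subsection{Log surfaces and orbifold Euler numbers}

A \emph{log surface} $(Y,B)$ consists of a normal projective surface and a $\Q$-divisor $B=\sum b_iB_i$ with $0<b_i\leq1$. We use the Minimal Model Program and the abundance theorem for log canonical (lc) surfaces \cite{Fu}, and adjunction with the different \cite[\S 4.1]{Ko}. For a pseudo-effective $\Q$-divisor $L$, the \emph{volume} $\vol(L)$ is the square of the positive part of its Zariski decomposition. We have $\vol(L)\geq L^2$, and adding a pseudo-effective divisor does not decrease the volume.

Let $e$ denote the topological Euler characteristic. Langer \cite[\S 3]{La} defines local numbers $\eo(p;Y,B)$ and a global number $\eo(Y,B)$, which is their integral with respect to $e$. At a smooth point $p$ of $Y$ the local number equals $1$ if $p$ does not lie on $B$, and $1-b_i$ if $p\in B_i$ is a smooth point of the support of $B$. We need the following results of \cite{La}.
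\begin{enumerate}[(L1)]
\item If $(Y,B)$ is lc and a multiple of $K_Y+B$ is effective then $(K_Y+B)^2\leq3\eo(Y,B)$ (Theorem 0.1).
\item If $f\colon(Y',B',p')\to(Y,B,p)$ is a finite map of germs with $K_{Y'}+B'=f^*(K_Y+B)$ then $\eo(p')=\deg f\cdot\eo(p)$ (the local form of Corollary 3.7; see Theorem 1.6 and \S 7).
\item Let $(Y,B)$ be lc at $p$. Then $\eo(p)\leq1$. If $p$ is not a quotient singularity then $\eo(p)=0$. If $Y$ is smooth at $p$ then $\eo(p)\leq(1-\frac12\mult_pB)^2$ (properties (0.2.1)--(0.2.3)).
\item For $B=t\{u^2=v^n\}\subseteq\C^2$ with $n\geq3$ and $t\leq\frac12$ we have (Theorem 9.4.2)
$$\eo(0)=1-2t+\tfrac n2\max\left(0,\,t-\tfrac12+\tfrac1n\right)^2.$$
\end{enumerate}
For a rational number $t\in(0,\frac12]$ we put
$$\lambda=\lambda(t)=\tfrac32\max\left(0,\,t-\tfrac16\right)^2 .$$

\begin{lemma}\label{lem:local}
Let $(Y,B)$ be lc at $p$.
\begin{enumerate}[(i)]
\item If $p$ lies on a component of $B$ with coefficient $1$ then $\eo(p)\leq0$.
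\item If $Y$ is smooth at $p$ and $B=tE$, where $p\in E$ is a cusp, then $\eo(p)\leq1-2t+\lambda$. For $t=\frac12$ the inequality is strict unless the cusp is ordinary.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (L2) and (L3) we may assume that $Y$ is smooth. Since the pair is lc, a branch with coefficient $1$ is smooth, say $\{u=0\}$. The log pullback of the pair under $(u,v)\mapsto(u^n,v)$ is lc. Hence $n\cdot\eo(p)\leq1$ for every $n$.

(ii) For a double point use (L4). The expression there does not increase with $n$, and for $t=\frac12$ it equals $1/(2n)$. For higher multiplicity (L3) gives $\eo(p)\leq(1-\frac32t)^2$. If $t\leq\frac49$ this is at most $1-2t$. If $t\geq\frac49$ it is at most $\frac19$, whereas $1-2t+\lambda\geq\frac16$.
\end{proof}

\subsection{Cuspidal curves}

Until the end of Section \ref{sec:pencil}, $\bar E\subseteq\PP^2$ is a cuspidal curve of degree $d$ and genus $g$ with $c\geq2$ cusps. We identify its points with the points of its normalization and we put
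$$x=c-2g+2.$$

\begin{lemma}\label{lem:Hurwitz}\
\begin{enumerate}[(i)]
\item If a rational map $\PP^2\dashrightarrow\PP^1$ has degree $k>0$ on $\bar E$ and is undefined at no more than $s$ cusps then $x\leq2k+s$.
\item $x\leq2d-3$ and $3c<d^2-d$.
\end{enumerate}
\end{lemma}

\begin{proof}
At a point where the map is defined, the ramification index is at least the multiplicity of $\bar E$. So (i) follows from the Hurwitz formula. The projection from a general point also ramifies at $d^*$ smooth points, where $d^*\geq3$ is the degree of the dual curve. Thus $x\leq2d-d^*$. The genus formula gives $2g+2c\leq(d-1)(d-2)$, that is, $3c\leq d^2-3d+x$.
\end{proof}

Let $X\to\PP^2$ be the minimal log resolution of some $s$ of the cusps. We always denote by $Q$ the reduced exceptional divisor, by $E$ the proper transform of $\bar E$ and by $K$ the canonical divisor. A blowup is \emph{outer} if its center lies on exactly one exceptional curve. For a resolved cusp of multiplicity $m$ let $p_1,\ldots,p_r$ be the multiplicities of the curve at the centers of the outer blowups. Put $\gamma_1=m$ and $\gamma_{i+1}=\gcd(\gamma_i,p_i)$. Then $p_i\leq\gamma_i$ and $\gamma_i\geq2$ for $i\leq r$, and $\gamma_{r+1}=1$.

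The multiplicity sequence consists of $m$, followed by the sequences given by the Euclidean algorithm for the pairs $(\gamma_i,p_i)$. Moreover, $K+Q$ is the pullback of $K_{\PP^2}$ plus, for each resolved cusp, twice the total transform of the first exceptional curve and the total transforms of the outer ones. Summing over the resolved cusps we get
\begin{equation}\label{eq:res}
\begin{aligned}
(K+Q)^2&=9-\textstyle\sum(4+r),\\
(K+Q)\cdot E&=-3d+\textstyle\sum\big(2m+\sum_ip_i\big),\\
2p_a(E)&=(d-1)(d-2)-\textstyle\sum\big((m-1)^2+\sum_i(\gamma_i-1)p_i\big).
\end{aligned}
\end{equation}
Since $Q\cdot E=s$, adjunction gives
\begin{equation}\label{eq:square}
(K+Q+tE)^2=(K+Q)^2+t(2-t)(K+Q)\cdot E+t^2(2p_a(E)-2+s).
\end{equation}

\section{Minimal models: construction}

\begin{notation}
Fix a rational number $t\in(0,\frac12]$. Let $\Lambda_t$ be the set of cusps at which $(\PP^2,t\bar E)$ is not lc and let $s_t=\#\Lambda_t$. Let $X_t\to\PP^2$ be the minimal log resolution of the cusps in $\Lambda_t$, and put $L_t=K+Q+tE$ on $X_t$.
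\end{notation}

The pair $(X_t,Q+tE)$ is lc. The set $\Lambda_t$ grows with $t$ and contains no double points.

\begin{remark}\label{rem:more}
If we resolve further cusps then $K+Q+tE$ on the new surface is the pullback of $L_t$ plus an effective exceptional divisor. Hence it is pseudo-effective if and only if $L_t$ is, and then the volumes are equal.
\end{remark}

We first run the Minimal Model Program for $(X_t,Q+tE)$ over $\PP^2$. The result is a morphism $\pi\colon Y_0\to\PP^2$ and an lc pair $(Y_0,Q_0+tE_0)$ whose log canonical divisor is $\pi$-nef. By the definition of $\Lambda_t$, the fiber of $\pi$ over each point of $\Lambda_t$ is one-dimensional. Then we run the absolute program
$$Y_0\to Y_1\to\cdots\to Y_n .$$
We denote by $Q_i$ and $E_i$ the direct images of $Q$ and $E$, and we put $U_i=Y_i\setminus Q_i$. We call $(Y_n,Q_n+tE_n)$ a \emph{minimal model}. If $L_t$ is pseudo-effective then its log canonical divisor is nef, with square $\vol(L_t)$. Otherwise it is a log Mori fiber space.

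For a constructible set $W\subseteq\PP^2$ put
$$e_t(W)=e(W\setminus\bar E)+(1-t)\,e(W\cap\bar E\setminus\Sing\bar E)+(1-2t+\lambda)\,\#(W\cap\Sing\bar E).$$
This function is additive. Since $e(\bar E)=2-2g$, we have
\begin{equation}\label{eq:et}
e_t(\PP^2)=3-tx+c\lambda .
\end{equation}

\begin{lemma}\label{lem:steps}
For every $i$ the following hold.
\begin{enumerate}[(i)]
\item Each curve contracted by $X_t\to Y_i$ is mapped to a point of $Q_i$. In particular, $U_i$ is an open subset of $U_0=\PP^2\setminus\Lambda_t$.
\item $Q_i$ has $s_t$ connected components.
\item $e_t(U_i)\leq e_t(U_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For $i=0$ this holds because the fibers over $\Lambda_t$ are connected and are not entirely contracted. Let $Z\subseteq Y_0$ be a one-dimensional fiber of $Y_0\to Y_i$. The component of $Z$ which is contracted first meets the log canonical divisor of $Y_0$ negatively, so it is not contained in $Q_0$. Call it $\ell$. The curve $\pi^{-1}(\pi(\ell))$ is connected and supports a divisor with positive square, whereas $Z$ is negative definite. Hence some component of $Q_0$ meets $Z$ and is not contained in it. Its image is a component of $Q_i$ passing through the image of $Z$.

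(ii), (iii) Let $\ell$ be the curve contracted by $Y_i\to Y_{i+1}$. If $\ell\subseteq Q_i$ then by (i) we have $U_{i+1}=U_i$ and no connected component of $Q_i$ disappears.

Assume that $\ell\not\subseteq Q_i$. By (i) it meets $Q_i$, and $U_{i+1}=U_i\setminus\ell$. Put $E'=E_i$ if $\ell\neq E_i$ and $E'=0$ otherwise. Since $\ell^2<0$, we have
$$(K_{Y_i}+\ell+Q_i+tE')\cdot\ell<0 .$$
So $\ell$ is rational and the different on its normalization has degree less than $2$. The different is effective. Its coefficient is at least $1$ at each point lying over $Q_i$ or over a singular point of $\ell\cap U_i$, and at least $t\mult_pE'$ over $p\in U_i$. It follows that $\ell$ meets $Q_i$ in a single point, which gives (ii). It also follows that $\ell\cap U_i\cong\C^1$ and
$$t\sum_{p\in\ell\cap U_i}\mult_pE'<1 .$$
In the definition of $e_t$ each point $p$ has weight at least $1-t\mult_p\bar E$. Hence $e_t(\ell\cap U_i)>0$ if $\ell\neq E_i$. If $\ell=E_i$ then $e_t(\ell\cap U_i)=1-t>0$. This gives (iii).
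\end{proof}

\section{Minimal models: properties}

\begin{theorem}\label{thm:model}
Let $t\in(0,\frac12]$ be rational.
\begin{enumerate}[(1)]
\item If $L_t$ is pseudo-effective then
\begin{equation}\label{eq:main}
tx\leq3+c\lambda-s_t(1-2t+\lambda)-\tfrac13\vol(L_t).
\end{equation}
The inequality is strict if $t=\frac12$, $s_t=0$ and some cusp is not ordinary.
\item If $L_t$ is not pseudo-effective then one of the following holds.
\begin{enumerate}[(a)]
\item $s_t=0$ and $d<3/t$.
\item $X_t$ has a $\PP^1$-fibration such that the induced pencil on $\PP^2$ has exactly one base point. Its degree $k$ on $\bar E$ satisfies $0<k<2/t$ and $x\leq2k+1$. Moreover, if $tk>1$ then
\begin{equation}\label{eq:bounded}
3(c-1)<\frac{2k(k-1)}{tk-1}.
\end{equation}
\end{enumerate}
\end{enumerate}
\end{theorem}

Note that if $s_t=0$ in (1) then $\vol(L_t)=(td-3)^2$.

\begin{proof}
(1) By abundance (L1) applies to the minimal model. Together with Lemmas \ref{lem:local} and \ref{lem:steps} it gives
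$$\tfrac13\vol(L_t)\leq\eo(Y_n,Q_n+tE_n)\leq e_t(U_n)\leq e_t(\PP^2)-s_t(1-2t+\lambda).$$
We conclude by \eqref{eq:et}. Strictness follows from Lemma \ref{lem:local}(ii).

(2) We may assume that $s_t>0$. We begin with an observation. Suppose that a $\PP^1$-fibration of $X_t$ induces a pencil with one base point. Then it descends to the smooth surface on which only this point is resolved. There the curve is still singular, since $c\geq2$, so it is not contained in a fiber. Thus $k>0$, and $x\leq2k+1$ by Lemma \ref{lem:Hurwitz}(i).

Assume that $Y_n$ is a log Mori fiber space over a curve. A general fiber $F$ of the induced fibration of $X_t$ satisfies $F\cdot(Q+tE)<2$. The orthogonal complement of the components of $Q$ is spanned by the pullback of a line, and $F^2=0$, so $F\cdot Q\neq0$. Hence $F\cdot Q=1$ and $tk<1$, so (b) holds.

Assume that $Y_n$ has Picard rank one and $-(K_{Y_n}+Q_n+tE_n)$ is ample. Then $Q_n$ is connected, so $s_t=1$ by Lemma \ref{lem:steps}(ii). We claim that there is a birational morphism from $X_t$ onto a Hirzebruch surface $\F_a$ such that $-K_{\F_a}-tE'$ is big, where $E'$ is the image of $E$.

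The surface $X_t$ dominates the minimal resolution $\widetilde Y$ of $Y_n$. Let $\widetilde E\subseteq\widetilde Y$ be the image of $E$. The divisor $-K_{\widetilde Y}-t\widetilde E$ is the pullback of an ample divisor plus an effective one. If $\widetilde Y\not\cong\PP^2$ we push it forward to a Hirzebruch surface. If $\widetilde Y\cong\PP^2$ then $X_t\to\widetilde Y$ factors through the blowup of a point, which lies on $Q_n$ by Lemma \ref{lem:steps}(i). The pullback of $Q_n$ then contains the exceptional curve, so the claim holds with $a=1$.

The ruling of $\F_a$ gives a pencil with one base point. Write $E'\sim k\Sigma+lF$, where $\Sigma^2=-a$ and $F$ is a fiber. Bigness gives $tk<2$ and $tl<a+2$. Since $E'$ is irreducible and singular, $l\geq ka$. Hence $a(tk-1)<2$. The curve $E'$ has at least $c-1$ singular branches and each of them is ramified over $\PP^1$. Therefore
$$3(c-1)\leq(2g-2+2k)+2(p_a(E')-g)=(k-1)(2l-ka).$$
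If $tk>1$ then
$$2l-ka<\frac{a(2-tk)+4}{t}\leq\frac1t\left(\frac{2(2-tk)}{tk-1}+4\right)=\frac{2k}{tk-1},$$
which proves \eqref{eq:bounded}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(1)]
Take $t=\frac12$, so $\lambda=\frac16$. If $L_t$ is not pseudo-effective then $d\leq5$ or $k\leq3$. In both cases $x\leq7$, that is, $c\leq2g+5$. Otherwise \eqref{eq:main} reads
$$c\leq3g+6-\tfrac12s_t-\vol(L_t).$$
If $c=3g+6$ then $s_t=0$, $d=6$ and all cusps are ordinary. Then $g+c=10$, so $g=1$ and $c=9$. By the Pl\"ucker formula the dual curve is a cubic, and it is smooth because it has genus one. Conversely, the dual of a smooth cubic is a cuspidal sextic with nine cusps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(2)]
Suppose that $x\geq15$. By Lemma \ref{lem:Hurwitz}(ii), $d\geq9$. In case (2)(b) of Theorem \ref{thm:model} we have $7\leq k<2/t$. This is impossible for $t=\frac13$. For $t=\frac14$, $\frac15$, $\frac16$ it gives, by \eqref{eq:bounded}, $c\leq38$, $c\leq70$, $c\leq168$ respectively. We now use these four values of $t$ in turn.

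Let $t=\frac13$, so $\lambda=\frac1{24}$. The divisor $L_t$ is pseudo-effective and \eqref{eq:main} gives $x\leq9+c/8$. So $c\geq48$, and $d\geq13$ by Lemma \ref{lem:Hurwitz}(ii).

Let $t=\frac14$, so $\lambda=\frac1{96}$. By the previous step $L_t$ is pseudo-effective. If $s_t=0$ then
$$x\leq12+\frac{d^2-d}{72}-\frac{(d-12)^2}{12}=15-\frac{5d^2-143d+1080}{72}<15 .$$
Thus $s_t\geq1$ and $x\leq10+(c-1)/24$. So $c\geq121$ and $d\geq20$.

Let $t=\frac16$, so $\lambda=0$. If $L_t$ is not pseudo-effective then $c\leq168$. Otherwise $x\leq18-4s_t-2\vol(L_t)$, so $s_t=0$ and $(d-18)^2\leq54$, hence $d\leq25$. In both cases $c<200$.

Let $t=\frac15$, so $\lambda=\frac1{600}$. Since $c\geq121$ and $d\geq20$, the divisor $L_t$ is pseudo-effective. We get
$$x\leq15+\tfrac{c}{120}-3s_t-\tfrac53\vol(L_t).$$
Here $\frac c{120}<\frac53$, and either $s_t\geq1$ or $\vol(L_t)=(\frac d5-3)^2\geq1$. Thus $x<15$; a contradiction.
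\end{proof}

\section{The structural pencil}\label{sec:pencil}

In this section $g$ is sufficiently large and $x\geq8$. In particular, $c$ and $d$ are large too.

\begin{proof}[Proof of Theorem \ref{thm:3}]
We first show that $L_{2/13}$ is not pseudo-effective. Suppose it is. By Remark \ref{rem:more}, $K+Q+\frac2{13}E$ is pseudo-effective on $X_{1/6}$. On this surface
$$L_{1/6}=\tfrac{65}{66}\left(K+Q+\tfrac2{13}E\right)+\tfrac1{66}(K+Q+E).$$
Inequality \eqref{eq:main} gives $s_{1/6}\leq2$ and $\vol(L_{1/6})\leq5$. Hence $\vol(K+E)\leq5\cdot66^2$.

The surface is rational, so $H^0(K+E)\cong H^0(E,\omega_E)$. This space has dimension $p_a(E)\geq g$. If $|K+E|$ mapped $X_{1/6}$ onto a surface we would have $\vol(K+E)\geq p_a(E)-2$, which is impossible for large $g$. So the image is a rational curve, of degree at least $p_a(E)-1$. The dualizing sheaf of an integral Gorenstein curve of positive arithmetic genus is globally generated. Hence the induced map to the normalization $\PP^1$ of the image is defined along $E$. As $\deg\omega_E=2p_a(E)-2$, its degree on $E$ is positive and at most $2$. Lemma \ref{lem:Hurwitz}(i) gives $x\leq4+s_{1/6}\leq6$; a contradiction.

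Thus Theorem \ref{thm:model}(2)(b) holds for $t=\frac2{13}$. Since $c$ is large, \eqref{eq:bounded} excludes $k\geq7$. Since $x\geq8$, we have $k\geq4$. It remains to show that $F\cdot Q=1$, where $F$ is a general fiber on $X_{2/13}$.

Suppose that $F\cdot Q\geq2$. Then the dual graph of the sum of $Q$ and two general fibers contains a loop, so $|K+Q+2F|\neq\emptyset$. Since $(K+E)\cdot F\leq4$, we also have $h^0(K+E-11F)\geq g-55>0$. Therefore
$$13L_{2/13}=11(K+Q+2F)+2(K+E-11F)+2Q$$
is linearly equivalent to an effective divisor; a contradiction.
\end{proof}

Fix a structural pencil as in Theorem \ref{thm:3}, with base point $q$ and degree $k$ on $\bar E$. Let $\rho_p$ be the ramification index at $p\in\bar E$. Put $j=\rho_q$ and
$$\varepsilon=\sum_{p\notin\Sing\bar E}(\rho_p-1)+\sum_{p\in\Sing\bar E\setminus\{q\}}(\rho_p-2).$$
All summands are non-negative. The Hurwitz formula reads $x=2k+2-j-\varepsilon$.

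\begin{lemma}\label{lem:lines}
Assume that $x\geq11$. Then $k\in\{5,6\}$, $j+\varepsilon\leq2k-9$, and the pencil consists of lines.
\end{lemma}

\begin{proof}
The first two claims follow from the Hurwitz formula. On $X_{2/13}$ the divisor $Q$ has one horizontal component and contains no fiber, and the Picard rank is $\#Q+1$. So each fiber has exactly one component not contained in $Q$. Thus every member of the pencil has irreducible support.

Suppose that some member is multiple. At each point $p\neq q$ of $\bar E$ lying on it we have $\rho_p\geq2\mult_p\bar E$, so $p$ contributes at least $\rho_p/2$ to $\varepsilon$. These $\rho_p$ add up to at least $k-j$. Hence $j+\varepsilon\geq(k+1)/2>2k-9$; a contradiction.

So all members are reduced and irreducible. The generic fiber of $\PP^2\setminus\{q\}\to\PP^1$ is an affine line, so the class of a member generates $\Pic(\PP^2\setminus\{q\})$. Hence the members are lines.
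\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:1}(3)]
Suppose that $x\geq11$. By Lemma \ref{lem:lines} the cusp $q$ has multiplicity $d-k$ and meets its tangent line with multiplicity $d-k+j$. So for this cusp $m=d-k$ and $p_1=j\leq3$ in the notation of \eqref{eq:res}. Since $\varepsilon\leq2$, at most two other cusps have multiplicity at least $3$, and none of them has multiplicity above $4$.

Let $X$ be the minimal log resolution of $q$ and of those cusps. It dominates $X_t$ for every $t\leq\frac12$. The divisor $L_{1/3}$ is pseudo-effective: otherwise Theorem \ref{thm:model}(2)(b) gives a pencil of degree $5$ on $\bar E$, and \eqref{eq:bounded} bounds $c$. By Remark \ref{rem:more}, for $t\in[\frac13,\frac12]$ the divisor $L=K+Q+tE$ on $X$ is pseudo-effective and its volume satisfies \eqref{eq:main}. We have $2k-j\geq9$ and we distinguish two cases.

\smallskip
\emph{Case $2k-j\geq10$.} We compute up to errors bounded by absolute constants. All outer blowups, apart from a bounded number, have $p_i=\gamma_i\in\{2,3,4\}$. Let $\sum'$ denote the sum over those. By \eqref{eq:res},
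\begin{gather*}
(K+Q)^2=-{\textstyle\sum'}1+O(1),\qquad (K+Q)\cdot E=-d+{\textstyle\sum'}p_i+O(1),\\
2p_a(E)=(2k-j-1)d-{\textstyle\sum'}p_i(p_i-1)+O(1).
\end{gather*}
We have $p_a(E)\geq g+c-3$ and $2g=c+O(1)$, so $3c\leq2p_a(E)+O(1)$. Hence \eqref{eq:main} gives $L^2\leq\vol(L)\leq2\lambda p_a(E)+O(1)$.

Take $t=\frac25$. Then $t^2-\lambda=\frac{47}{600}$ and $t(2-t)=\frac{384}{600}$, so by \eqref{eq:square}
$$\big(47(2k-j-1)-384\big)d+{\textstyle\sum'}\big(384p_i-600-47p_i(p_i-1)\big)\leq O(1).$$
The coefficient of $d$ is at least $39$. For $p_i=2,3,4$ the summands equal $74$, $270$, $372$. Thus $d$ is bounded; a contradiction.

\smallskip
\emph{Case $2k-j=9$.} Now $\varepsilon=0$, $x=11$, and $(k,j)$ is $(5,1)$ or $(6,3)$. Only $q$ is resolved. Take $t=\frac13$. Since $q$ has large multiplicity, $s_t=1$. We have $2p_a(E)\geq2g+2(c-1)=3(c-1)-8$, so \eqref{eq:main} gives
\begin{equation}\label{eq:upper}
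\vol(L)\leq-3+\tfrac18(c-1)\leq-\tfrac83+\tfrac1{12}p_a(E).
\end{equation}

The multiplicity sequence of $q$ starts with $d-k$, followed by $\lfloor(d-k)/j\rfloor$ terms equal to $j$. So the exceptional curves $T_1,\ldots,T_6$ of the second to seventh blowups form a chain of $(-2)$-curves disjoint from $E$, with $L\cdot T_1=-1$ and $L\cdot T_i=0$ for $i>1$. The negative part of $L$ therefore contains the bark $\Bk T=\sum_i\frac{7-i}7T_i$, and
\begin{equation}\label{eq:lower}
\vol(L)\geq(L-\Bk T)^2=L^2+\tfrac67 .
\end{equation}

If $r\geq2$ then $j=3$, $\gamma_i=3$ for $2\leq i\leq r$, and $p_i=3$ for $i<r$. Put $\nu=28$ if $k=5$ and $\nu=26$ if $k=6$. Then \eqref{eq:res} and \eqref{eq:square} give
\begin{align*}
2p_a(E)&=8d-\nu-2\textstyle\sum_{i\geq2}p_i,\\
L^2&=5-r+\tfrac59\big(-d-9+\textstyle\sum_{i\geq2}p_i\big)+\tfrac19(2p_a(E)-1).
\end{align*}
We substitute these into \eqref{eq:upper} and \eqref{eq:lower}. The terms with $d$ cancel and we obtain
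$$\frac67\leq\frac{5\nu-112}{72}+\sum_{i\geq2}\Big(1-\frac5{12}p_i\Big).$$
For $k=5$ the right hand side equals $\frac7{18}$. For $k=6$ only the last summand can be positive, so the right hand side is at most $\frac14+\frac7{12}=\frac56$. In both cases this is a contradiction.
\end{proof}

\section{Curves with $2g+6$ cusps}

We construct five-sheeted covers of the affine line all of whose ramification points are cusps. We use the complex reflection group $G=G_{32}$ acting on $V=\C^4$. Its reflections have order $3$, and it has $40$ mirrors $H=\{\ell_H=0\}$. It is the Shephard group associated with the Coxeter group $A_4$, so by a theorem of Orlik and Solomon \cite{OS} the two groups have the same discriminant. Explicitly, there are basic invariants $a_2,\ldots,a_5$ of $G$, with $\deg a_i=6i$, such that the discriminant of
$$f_v(y)=y^5+a_2(v)y^3+a_3(v)y^2+a_4(v)y+a_5(v)$$
is a nonzero constant times $\prod_H\ell_H(v)^3$. A vector $v$ lying on exactly one mirror is mapped to a smooth point of the discriminant hypersurface in $V/G$. Then $f_v$ has one double root and three simple roots.

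\begin{proof}[Proof of Theorem \ref{thm:2}]
Fix $b\in\{0,\ldots,19\}$. For every large $n$ we construct a curve of genus $20n-5-b$.

\smallskip
\emph{The construction.} The polynomial $y^5-zy+1$ defines a map from the $z$-line $\C^1$ to $V/G$. Its discriminant $5^5-4^4z^5$ has five simple zeros $z_1,\ldots,z_5$. Let $T$ be the normalization of $\C^1\times_{V/G}V$. It is a smooth, possibly disconnected, curve with $T/G=\C^1$, and it comes with an equivariant map $\Phi_0\colon T\to V$.

Choose $\tau_i\in T$ over $z_i$. The vector $\Phi_0(\tau_i)$ lies on a unique mirror $H_i$. The map $T\to\C^1$ has ramification index $3$ at $\tau_i$, and $\ell_{H_i}\circ\Phi_0$ is a local parameter there. Choose $b$ further points $z_6,\ldots,z_{5+b}$, points $\tau_i\in T$ over them, and arbitrary mirrors $H_i$.

Let $M$ be the set of equivariant regular maps $\Phi\colon T\to V$ such that $\ell_{H_i}\circ\Phi$ vanishes at $\tau_i$ to order at least $7$ for $i\leq5$, and at least $3$ for $i>5$. For $i\leq5$ equivariance allows exactly the orders congruent to $1$ modulo $3$, so the order $7$ occurs. The set $M$ is a free $\C[z]$-module of rank $4$. Let $\Psi_1,\ldots,\Psi_4$ be a basis. Take a monic polynomial $h\in\C[z]$ of degree $n$ divisible by $\prod_i(z-z_i)^3$, and general polynomials $h_1,\ldots,h_4$ of degree at most one. Put
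$$\Phi=h\Phi_0+\sum_\alpha h_\alpha\Psi_\alpha\in M .$$
The functions $a_i\circ\Phi$ are polynomials in $z$, so $f_\Phi(y)=0$ defines a curve $C\subseteq\C^2$.

\smallskip
\emph{The affine part.} At a point of $T$ not lying over any $z_i$ the values of the $\Psi_\alpha$ form a basis of $V$. So the eight coefficients of the $h_\alpha$ are affine coordinates on the space of $1$-jets of $\Phi$ at that point. Jets which are tangent to a mirror or lie on two mirrors form a subset of codimension two. Hence, away from the $z_i$, the general map $\Phi$ meets the mirrors transversally and one at a time. Also by generality, $\Phi(\tau_i)$ lies on no mirror other than $H_i$, and the orders of vanishing are exactly $7$ and $3$.

It follows that the discriminant of $f_\Phi$, as a polynomial in $z$, has order $7$ at $z_1,\ldots,z_5$, order $9$ at the other $z_i$, and order $3$ at its remaining zeros. Over a zero of order $\mu$ the curve $C$ has three unramified smooth points and one point of type $u^2=v^\mu$. The latter is a cusp with ramification index $2$.

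\smallskip
\emph{The branches at infinity.} As $z\to\infty$, the norm of $\Phi_0$ grows like $|z|^{1/24}$, because $V\to V/G$ is finite and homogeneous. For large $n$ the term $h\Phi_0$ dominates in $\Phi$. Put $N=24n+1$. Then $a_4\circ\Phi\sim-z^N$, and $a_i\circ\Phi=o(|z|^{iN/4})$ for $i\neq4$.

So four roots of $f_\Phi$ are asymptotic to the four values of $z^{N/4}$. They form one branch, since $N$ is odd. The fifth root is a Laurent series in $1/z$ of smaller growth. In particular, the discriminant has degree $5N$. The number of cusps of $C$ is therefore
$$5+b+\tfrac13(5N-35-9b)=40n-5-2b .$$

Subtract from $y$ the polynomial part of the fifth root. This is an automorphism of $\C^2$. Let $\bar E\subseteq\PP^2$ be the closure of the image of $C$. It meets the line at infinity in two points. One is the smooth point $[z:y:1]=[1:0:0]$, given by the fifth root. The other is $[0:1:0]$, where $\bar E$ has a single branch, of multiplicity $N-4$.

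Thus $\bar E$ has one branch at each point, so it is irreducible and cuspidal. It has $c=40n-4-2b$ cusps. The Hurwitz formula for the function $z$ gives $2g+8=(40n-5-2b)+3$. Hence $g=20n-5-b$ and $c=2g+6$.
\end{proof}

\end{document}
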